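# Finite-time blowup from arbitrarily small smooth perturbations of a stably stratified fluid at rest

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the unforced two-dimensional inviscid Boussinesq equations in a periodic channel. We prove that the stably stratified rest state is a limit, in the $C^\infty$ topology, of smooth initial data whose solutions blow up in finite time. For each prescribed size of the perturbation, blowup also occurs under sufficiently weak velocity damping. The singularity develops from the parametric instability of a small internal gravity wave.

## 1. Introduction

Let $\mathbb T$ be a circle of any length and let $\Omega=\mathbb T\times[0,\pi]$. For $\nu\ge0$ consider

$$\partial_tu+u\cdot\nabla u+\nu u+\nabla p=b\,e_2,\qquad \partial_tb+u\cdot\nabla b=0,\qquad \operatorname{div}u=0,\qquad u_2|_{\partial\Omega}=0. \tag{1}$$

The stably stratified rest state is $(u,b)=(0,x_2)$. We call $(u,b)$ *compatible* if $u_1$ extends evenly, and $u_2$ and $b-x_2$ extend oddly, to smooth functions on $\mathbb D=\mathbb T\times(\mathbb R/2\pi\mathbb Z)$.

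Castro, Córdoba and Lear [1] proved that for $\nu=1$, compatible perturbations that are small in a high Sobolev norm give global solutions that relax to a stratified state. They ask how damping affects regularity, and remark that without dissipation the rest state could conceivably be unstable. We show that small perturbations can in fact become singular.

**Theorem 1.** For every $k\in\mathbb N$ and $\varepsilon>0$ there is $\nu_0>0$ with the following property. For each $\nu\in[0,\nu_0]$, system (1) has a smooth compatible solution on a finite interval $[0,T_*)$ with

$$\|u(0)\|_{C^k}+\|b(0)-x_2\|_{C^k}<\varepsilon$$

such that, along a particle path $x(t)$ staying away from the walls,

$$\liminf_{t\uparrow T_*}\ \partial_2b(t,x(t))=-\infty. \tag{2}$$

Write $v^\perp=(-v_2,v_1)$. For a wave number $n$ of $\mathbb T$, the internal wave

$$b^w=x_2-\frac\delta n\sin x_2\,\sin n(x_1-ct),\qquad u^w=c\nabla^\perp(b^w-x_2),\qquad c=(n^2+1)^{-1/2},$$

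is an exact compatible solution for $\nu=0$. Theorem 1 follows from the next result by fixing $n$ and taking $\delta$ small.

**Theorem 2.** There are $n_0,\delta_0>0$ such that, for $n\ge n_0$ and $0<\delta\le\delta_0$, Theorem 1 holds with the smallness condition replaced by $\|(u,b)(0)-(u^w,b^w)(0)\|_{C^k}<\varepsilon$.

Thus, without damping, there is no small-data global regularity theorem near the rest state in any Sobolev space, in the channel or on the torus. With damping, the radius of any ball of globally regular data tends to zero with $\nu$.

The scaling $(u,b)(t)\mapsto(Nu(Nt),N^2b(Nt))$ multiplies $\nu$ by $N$. So the system of [1], with $\nu=1$, also has smooth solutions that blow up from everywhere stably stratified data. We make no claim about the whole plane or about generic data.

### Previous results

*Near stable stratification.* With strong damping, Bianchini and Conti [2] proved asymptotic stability in $H^k(\mathbb T\times\mathbb R)$ for all $k>2$. Without damping, the longest known lifespan for perturbations of size $\varepsilon$ is of order $\varepsilon^{-2}$, due to Jurja and Widmayer [3] on $\mathbb R^2$. Bianchini and Martínez-Zoroa [4] proved ill-posedness in the critical space $H^2$. Small internal waves are spectrally unstable by Bianchini, Maspero and Pasquali [5], and nonlinearly unstable for small positive viscosity by Bianchini, Franzoi and Maspero [6]. None of these results produces a singularity from smooth data.

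*Blowup.* Chen and Hou [7] proved blowup at a boundary from smooth data, with computer assistance. Forced blowup was obtained by Córdoba, Laín-Sanclemente and Martínez-Zoroa [8], and with a smooth force by Alpöge and Buckmaster [9]. After OpenAI's construction for the Euler equations [10], unforced blowup from smooth data was proved on $\mathbb T^2$ by Chen, Hou and Xiang [12], and on $\mathbb R^2$ by Shao, Wei and Zhang [13, Theorem 1.4]. In the latter result the buoyancy may be small in $L^\infty$.

A periodic or compactly supported buoyancy cannot be stably stratified everywhere. To our knowledge, Theorem 1 is the first blowup result for small smooth perturbations of the stable rest state.

### Method and credit

We add localized waves of increasing frequency, each amplified by its predecessor, following the program of Córdoba and Martínez-Zoroa [8, 14].

From [10] we take two ideas: solving the correction equation as a two-point boundary value problem under an upper bound on the pressure Hessian, and using a one-sided wave profile to preserve that bound. Frequency-truncated approximate solutions of slowly increasing accuracy are used as in Alpöge, Buckmaster and Coiculescu [11]. The amplitude equation is classical geometric optics [15], and its Lagrangian form also appears in [13]. Our time weights are in the spirit of Grenier [16].

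The boundary value problem is coercive only on a short time interval, whereas small data oscillate for a long time. Three new ingredients overcome this.

1. The internal wave amplifies short waves at a rate close to $3\sqrt3\,\delta/16$. This is *more than half* of the energy bound $\delta/2$ for the growth of arbitrary perturbations. Quadratic errors can therefore be corrected forward in time over very long intervals.
2. One wave amplified in this way can be used to give a second wave horizontal crests at a moment when its shear almost vanishes. We call this configuration a *cusp*.
3. A cusp generates another cusp of any smaller width. The amplification is exponential in a negative power of the width, and the pressure Hessian has the required sign.

The proof below uses no theorem from these references.

## 2. Lagrangian setting

### 2.1. Damping as variable gravity

We solve the undamped system with force $g(t)\,b\,e_2$, starting at a time $-T$, where

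$$g(t)=(1-\nu(t+T))^{-2}. \tag{3}$$

If $(\tilde u,\tilde b)$ is such a solution and $t+T=(1-e^{-\nu s})/\nu$, then $u(s)=e^{-\nu s}\tilde u(t)$ and $b(s)=\tilde b(t)$ solve (1) with the same data. For $\nu=0$ take $s=t+T$. We choose $\nu_0$ last, so $g$ will be as close to $1$ as we wish. Always $\frac12\le g\le2$.

### 2.2. States

Put $\beta=b^w(0,\cdot)$. A *state* on a compact time interval $I$ is a pair $\mathcal U=(X,P)$ with $X-y\in C^2(I;C^\infty(\mathbb D))$ and $P\in C(I;C^\infty(\mathbb D))$, where $X_1,P$ are even and $X_2$ is odd in $y_2$. With $F=\nabla X$, its residual is

$$R^m=X_{tt}+g(X_2-\beta)e_2+(\operatorname{cof}F)\nabla P,\qquad R^c=\det F-1 .$$

Set $\|R(t)\|=\sup_y(|R^m|+|R^c|+|R^c_t|+|R^c_{tt}|)$.

If $R=0$, then $X(t)$ is a local diffeomorphism of $\mathbb D$ homotopic to the identity, hence a diffeomorphism. The formulas $u\circ X=X_t$ and $b\circ X=\beta$ then define a smooth compatible solution with gravity $g$.

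Whenever $F$ is invertible, define

$$H=(g\,e_2\otimes\nabla\beta-F_{tt})F^{-1},$$

$$\Gamma(t)=\sup_y\sup_{|\xi|^2+r^2=1}\big|\xi\cdot F_tF^{-1}\xi+r\,\xi\cdot(F^{-T}\nabla\beta-ge_2)\big| .$$

For an exact solution, $H$ is the Hessian of the full pressure. The inequality $H\le K$ is meant in the sense of quadratic forms.

### 2.3. Plane waves at one particle

Let $y^*=(0,\pi/2)$ and $\tau_0=(1,\delta)$, so that $\nabla\beta(y^*)=\tau_0^\perp$. A *frame* is a $C^2$ matrix function $F(t)$ with determinant near $1$. An example is the *central frame* $F(t,y^*)$ of a state. The matrix $H$ of a frame is defined using $\nabla\beta(y^*)$.

A *direction* is a vector $\tau=e_2+p\tau_0$ with $p\in\mathbb R$ and $|\tau|\le3$. Put

$$m=-\tau^\perp,\qquad V=F\tau,\qquad W=F\tau_0 .$$

Then $m\cdot\tau_0=\tau\cdot\nabla\beta(y^*)=1$, and

$$\det(W,V)=\det F,\qquad(\operatorname{cof}F)m=-V^\perp,\qquad V''+HV=ge_2.$$

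For an exact solution, $\nabla b=W^\perp$ at the particle $y^*$. In particular $\partial_2b=W_1$.

The *amplitude equation* is

$$(|V|^2a')'=-gV_2\,a. \tag{4}$$

We also write it as $z'=\mathsf Mz$, with

$$z=(a,|V|^2a'),\qquad \mathsf M=\begin{pmatrix}0&|V|^{-2}\\-gV_2&0\end{pmatrix}.$$

The function $B=|V|a$ satisfies

$$B''=UB,\qquad U=\frac{|V|''}{|V|}-\frac{gV_2}{|V|^2}=\frac{\det(V,V')^2}{|V|^4}-\frac{V\cdot HV}{|V|^2}. \tag{5}$$

Suppose $\det F=1$ and $a$ solves (4). Then $F^+=F+aV\otimes m=F(\mathrm{Id}+a\tau\otimes m)$ has determinant one, and

$$F^+\tau_0=W+aV,\qquad F^+(\tau+\Delta\tau_0)=(1+\Delta a)V+\Delta W\quad(\Delta\in\mathbb R), \tag{6}$$

$$H^+=H+h[a]\,\frac{V^\perp\otimes V^\perp}{|V|^2},\qquad h[a]:=gaV_1+2a'\det(V,V'). \tag{7}$$

To check (7), differentiate to get $H^+-H=(a''V+2a'V'+gae_2)\otimes V^\perp$. By (4), the vector in parentheses is orthogonal to $V$. Its product with $V^\perp$ is $h[a]$.

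### 2.4. The internal wave

Let $(X^w,P^w)$ be the exact state of $(u^w,b^w)$, with $g=1$ and $X^w(0,y)=y$. Put $\mu=3\delta/5$.

**Lemma 3.** If $n$ is large and $\delta$ is small, independently of each other, the following hold.

(a) Every spatial derivative of $X^w-y$, $X^w_t$, $X^w_{tt}$ and $P^w$ grows at most polynomially in $t$, and $|F^w|+|F^w_t|\le C(1+|t|)$. Moreover $H^w$ is bounded and $\Gamma^w\le\mu$.

(b) The central frame is periodic. For $\tau$ in an open interval $\mathcal C$ of directions, $V_2>0$ and $\frac43<V_1/V_2<2$. For these directions, (4) has a Floquet solution $z^w_\tau$ with negative multiplier and exponent $\sigma(\tau)>\mu/2$.

*Proof.* In coordinates moving with speed $c$, the velocity is the steady field $c\nabla^\perp\beta$. Its streamlines are periodic graphs. So its flow satisfies

$$\phi_{t+\Theta(\beta(y))}(y)=\phi_t(y)-(2\pi/n)e_1$$

for a smooth positive periodic function $\Theta$. Iterating and differentiating this identity gives the growth bounds. The symmetry $x\mapsto(-x_1,\pi-x_2)$ gives $\Theta(\pi-s)=\Theta(s)$, so $\Theta'(\pi/2)=0$. Hence $F^w(t,y^*)$ is periodic. Its frequency is $\omega=1+O(1/n)$.

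With $\vartheta=n(x_1-ct)$, we have

$$\nabla u^w=\delta\sin x_2\sin\vartheta\;e_2\otimes e_1+O(\delta/n),\qquad \nabla b^w-e_2=-\delta\sin x_2\cos\vartheta\;e_1+O(\delta/n).$$

On the unit sphere, $|\xi_1(\xi_2\sin\vartheta-r\cos\vartheta)|\le\frac12$. Thus $\Gamma^w\le\delta/2+O(\delta/n)\le\mu$.

Over one period of the central path, $x_2=\pi/2+O(\delta/n)$ and $\vartheta=-\omega t+O(1/n)$. Therefore

$$V=(p,\ 1+p\delta\cos\omega t)+O(\delta/n).$$

Choose $p>0$ with $(1+p^2)^{-1/2}=\omega/2$, so that $p=\sqrt3+O(1/n)$. Write $|V|^2=(1+p^2)(1+\epsilon_1)$ and $V_2=1+\epsilon_2$. Up to $O(\delta^2+\delta/n)$, we have $\epsilon_1=\frac{\sqrt3}2\delta\cos\omega t$ and $\epsilon_2=\sqrt3\,\delta\cos\omega t$.

The complex variable $Z=z_1+i\omega z_2/2$ obeys

$$Z'=-\tfrac{i\omega}2Z+\tfrac{i\omega}4\big[(\epsilon_1-\epsilon_2)Z-(\epsilon_1+\epsilon_2)\bar Z\big]+O(\delta^2)|Z| .$$

Its period map is

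$$Z\mapsto-\Big(Z-2\pi i\,\tfrac{3\sqrt3}{16}\,\delta\,\bar Z\Big)+O(\delta^2+\delta/n)|Z| .$$

The real-linear map $Z\mapsto i\bar Z$ has eigenvalues $\pm1$. Hence $\sigma/\delta=3\sqrt3/16+O(\delta+1/n)>0.3$. All the inequalities persist for nearby $p$. ∎

Fix such $n$ and $\delta$ from now on.

**Incoming solutions.** Let $\tau\in\mathcal C$ and suppose $\mathsf M-\mathsf M^w_\tau\in L^1(-\infty,t_+)$. The propagator $\Psi^w$ of $\mathsf M^w_\tau$ satisfies $|\Psi^w(t,s)|\le Ce^{\sigma(t-s)}$ for $s\le t$. So the Volterra equation

$$z(t)=z^w_\tau(t)+\int_{-\infty}^t\Psi^w(t,s)(\mathsf M-\mathsf M^w_\tau)(s)\,z(s)\,ds$$

has a unique solution with $e^{-\sigma t}z$ bounded. We call its nonzero multiples *incoming*.

The function $e^{-\sigma t}z$ depends continuously, in the supremum norm, on $\tau$ and on $\mathsf M-\mathsf M^w_\tau\in L^1$. Also $|z(t)|\asymp e^{\sigma t}$, locally uniformly in these data. When $\mathsf M$ is given only for $t\ge-T$, we extend it by $\mathsf M^w_\tau$.

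## 3. Inserting one wave

An *$A$-state* on $I=[t_-,t_+]$ is a state for which $X-y$ and $P$ have spatial frequencies at most $A$, and $|X-y|,|X_t|,|X_{tt}|,|P|,|I|\le A$. We use one of two hypotheses, each with its own weight $\bar\rho$.

* **(F)** $\int_I(\Gamma-\mu)_+\le\log A$. Here $\bar\rho(t)=e^{\mu(t-t_+)}$.
* **(B)** For some $t_0\in I$ and $K>0$, we have $\int_{t_-}^{t_0}\Gamma\le\log A$, $H\le K$ on $[t_0,t_+]\times\mathbb D$, and $K(t_+-t_0)^2\le1$. Here $\bar\rho=1$.

**Proposition 4.** There are a constant $Q_0$ and thresholds $A_*(N)$ with the following property. Let $A\ge A_*(N)$ and $\lambda=A^Q$ with $Q\ge Q_0$. Let $\mathcal U$ be an $A$-state satisfying (F) or (B), with $\|R(t)\|\le\lambda^{-2}\bar\rho(t)$. Let $a\not\equiv0$ solve (4) for its central frame and a direction $\tau$. Assume that $\rho=|z|/A$ satisfies

$$\rho^2\le\bar\rho,\qquad \rho(s)\le A\rho(t)\quad(s\le t). \tag{8}$$

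Then there are a $\lambda^2$-state $\mathcal U^+$ and a function $\varkappa:\Omega\to[-1/A,1]$ with $\varkappa(y^*)=1$ such that:

(a) $\|R^+\|\le\lambda^{-N}$.

(b) On $\Omega$, up to errors of size at most $1/A$,

$$F^+=F+\varkappa(y)\,a(t)V(t)\otimes m,\qquad H^+=H+\varkappa(y)\,h[a](t)\frac{V^\perp\otimes V^\perp}{|V|^2}(t).$$

The first error bound includes two time derivatives.

(c) For $l\le\min(N,Q/Q_0)$, the $C^l$ norms of $X^+-X$, of its first two time derivatives, and of $P^+-P$ are at most $\lambda^{-1}+\lambda^{2l}\rho(t)$.

With the other data fixed, $\mathcal U^+$ depends continuously on $a$.

*Proof.* In this proof, exponents denoted by $C$ do not depend on $N$, on $Q$, on the number of derivatives, or on the iteration index. Multiplicative constants may depend on the last two.

By Bernstein's inequality, spatial derivatives of order $l$ of $F,F_t,F_{tt},F^{-1}$ are at most $C_lA^{C(l+1)}$. Put $\Lambda=A^{C_0}$. We first choose $C_0$ large, and then $Q_0$ large. Define

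$$\mathcal L_F\zeta=F\zeta_{tt}+2F_t\zeta_t+g(\zeta\cdot\nabla\beta)e_2=(F\zeta)_{tt}+HF\zeta .$$

**Step 1: the mean problem.** We solve

$$\mathcal L_F\zeta+F^{-T}\nabla q=\mathsf f,\qquad\operatorname{div}\zeta=\mathsf h,\qquad\text{where }\int_{\mathbb D}\mathsf h=0. \tag{9}$$

Suppose that spatial derivatives of each order $l$ of $\mathsf f,\mathsf h,\mathsf h_t,\mathsf h_{tt}$ are at most $C_l\Lambda^l\bar\rho$. We claim that a linear solution operator gives bounds $C_l'\Lambda^{l+C}\bar\rho$ for the derivatives of $\zeta,\zeta_t,\zeta_{tt},q$.

Subtracting a gradient field with divergence $\mathsf h$ reduces to $\mathsf h=0$. Let $\mathbb P$ be the Leray projection. The equation becomes $\mathbb PF^T\mathcal L_F\zeta=\mathbb PF^T\mathsf f$. This is an ODE on divergence-free $L^2$ fields, and its leading coefficient $\mathbb PF^TF$ has inverse bounded by $A^C$.

For $\xi=F\zeta_t$ and $r=-\zeta\cdot\nabla\beta$, the equation reads

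$$\xi_t+F_tF^{-1}\xi-gre_2+F^{-T}\nabla q=\mathsf f,\qquad r_t+\xi\cdot F^{-T}\nabla\beta=0 .$$

Since $\int\xi\cdot F^{-T}\nabla q=0$, we obtain

$$\Big|\frac d{dt}\|(\xi,r)\|_{L^2}\Big|\le\Gamma\|(\xi,r)\|_{L^2}+\|\mathsf f\|_{L^2}. \tag{10}$$

In case (F), impose zero Cauchy data at $t_-$ and use (10).

In case (B), impose $\zeta(t_0)=\zeta(t_+)=0$. For $\eta=F\zeta$, the Poincaré inequality in time gives

$$\int_{t_0}^{t_+}\!\!\int(|\eta_t|^2-\eta\cdot H\eta)\ge(1-\pi^{-2})\int_{t_0}^{t_+}\!\!\int|\eta_t|^2 .$$

The Lax–Milgram theorem gives a unique solution on $[t_0,t_+]$. The ODE bounds its second time derivative, and then its $C^2_tL^2$ norm, with a loss $A^C$. Continue it backward to $t_-$ using (10).

In both cases the solution operator has norm at most $A^C$ from $C_tL^2$ to $C_t^2L^2$, both weighted by $1/\bar\rho$. Spatial differentiation, justified by difference quotients, preserves the constraint and the conditions in time. A commutator with $l\ge1$ derivatives on a coefficient costs at most $C_lA^{Cl}\le C_l\Lambda^l$, including the norm of the solution operator. Induction and Sobolev embedding prove the claim for $\zeta$. The equation gives it for the mean-zero function $q$. Uniqueness gives the reflection symmetry.

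**Step 2: the amplitude equation near $y^*$.** The propagator of (4) satisfies

$$|\Psi(t,s)|\le A^C\rho(t)/\rho(s)\qquad(s\le t). \tag{11}$$

Indeed, write any other solution as $k_1z+k_2z^\perp/|z|^2$. The Wronskian $k_2$ is constant, and $|k_1'|\le2|\mathsf M||k_2|/|z|^2$. Now use (8).

On the ball $\mathcal B=\{|y-y^*|\le1/\Lambda\}$ put $V=F(t,y)\tau$ and consider

$$V\cdot\mathcal L_F(a\tau)=(|V|^2a_t)_t+gV_2(\partial_\tau\beta)\,a=0. \tag{12}$$

Its coefficient matrix differs from the central one by at most $A^C/\Lambda$. By Gronwall's inequality, (11) persists on $\mathcal B$.

Let $a(t,y)$ solve (12) with the same data $z(t_-)$ as $a(t)$. By Duhamel's formula, each $y$-derivative costs a factor $A^C\le\Lambda$ and preserves the weight $\rho$. The same holds for the inhomogeneous equation with zero data. In particular, $a(t,y)-a(t)$ and its first two time derivatives are at most $A^C/\Lambda$.

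Put $\mathbf a=\chi(y)a(t,y)$. Here $0\le\chi\le1$ is a cutoff at scale $1/\Lambda$, supported in $\mathcal B$, with $\chi(y^*)=1$.

**Step 3: profiles.** Choose an odd $2\pi$-periodic function $f$ with

$$f'(0)=1,\qquad-1/A\le f'\le1,\qquad|f^{(l)}|\le C_lA^l .$$

One obtains $f'$ from an even bump of width $1/A$ by subtracting its mean and normalizing. Let $f_{-1}$ be the mean-zero primitive of $f$.

A *profile* is a function of $(t,y,\theta)$, periodic in $\theta$, that is independent of $\theta$ outside $\mathcal B$. We work in $\Omega$ and extend by reflection. Profiles will be evaluated at $\theta=\lambda m\cdot(y-y^*)$, so $\nabla$ acts on them as $\nabla_\lambda=\nabla_y+\lambda m\partial_\theta$.

Let $\langle\cdot\rangle$ denote the mean in $\theta$. Write $\varphi=\mathcal O(\epsilon)$ if derivatives in $(y,\theta)$ of every order $l$ satisfy

$$|\partial^l\langle\varphi\rangle|\le C_l\Lambda^l\epsilon\bar\rho,\qquad|\partial^l(\varphi-\langle\varphi\rangle)|\le C_l\Lambda^l\epsilon\rho .$$

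For displacements, their gradients and $R^c$, this notation includes two time derivatives.

Since $\rho^2\le\bar\rho\le1$, we have $\mathcal O(\epsilon)\mathcal O(\epsilon')=\mathcal O(\epsilon\epsilon')$. Since $\det(m,m)=0$, we also have

$$\det(\nabla_\lambda\varphi,\nabla_\lambda\psi)=\mathcal O(\Lambda^2\lambda\epsilon\epsilon')\qquad\text{if }\varphi=\mathcal O(\epsilon),\ \psi=\mathcal O(\epsilon'). \tag{13}$$

All nonlinear terms in $R$ are Jacobians of this form.

**Step 4: the first approximation.** Set

$$\zeta^0=\lambda^{-1}\mathbf af\,\tau-\lambda^{-2}(\partial_\tau\mathbf a)f_{-1}\frac m{|m|^2},\qquad q^0=\lambda^{-2}f_{-1}\frac{V^\perp\cdot\mathcal L_F(\mathbf a\tau)}{|V|^2},$$

and

$$\mathcal U^0=\mathcal U(t,y+\zeta^0)+(0,q^0).$$

The terms of order $\lambda^{-1}$ in $\operatorname{div}_\lambda\zeta^0$ cancel. Applying (13) to the components along $\tau$ and $m$ then gives $\det(\mathrm{Id}+\nabla_\lambda\zeta^0)=1+\mathcal O(\Lambda^C\lambda^{-2})$.

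The chain rule, Taylor's formula and the bound on $R(\mathcal U)$ give

$$R^m(\mathcal U^0)=\lambda^{-1}f\,\mathcal L_F(\mathbf a\tau)-\lambda V^\perp\partial_\theta q^0+\mathcal O(\Lambda^C\lambda^{-2}).$$

The two displayed terms cancel by (12). Hence $R(\mathcal U^0)=\mathcal O(\epsilon_0)$ with $\epsilon_0=\Lambda^C\lambda^{-2}$. Also

$$\nabla_\lambda X^0=\tilde F+\mathcal O(\Lambda^C/\lambda),\qquad\text{where }\tilde F=F+\alpha V\otimes m,\quad\alpha=\mathbf af'. \tag{14}$$

**Step 5: improving the residual.** Put $\epsilon_i=\lambda^{-i/2}\epsilon_0$. We construct $\mathcal U^i$ with

$$R(\mathcal U^i)=\mathcal O(\epsilon_i),\qquad\mathcal U^{i+1}-\mathcal U^i=\mathcal O(\Lambda^C\epsilon_i).$$

These bounds keep (14) valid for $F^i=\nabla_\lambda X^i$. They also keep $\nabla_\lambda P^i-\nabla P=\mathcal O(\Lambda^C)$, with $C$ independent of $i$.

Write $R=R(\mathcal U^i)$ and $Y=(\operatorname{cof}F^i)\nabla_\lambda P^i$. We add an increment of the form

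$$(\dot X,\dot P)=(F^i\zeta,\ \zeta\cdot\nabla_\lambda P^i+q).$$

When two functions are varied by $\zeta\cdot\nabla_\lambda$ of themselves, their Jacobian $J$ varies to first order by $\operatorname{div}_\lambda(J\zeta)$. So the new residuals are exactly

$$R^m+\mathcal L_{F^i}\zeta+(\operatorname{cof}F^i)\nabla_\lambda q+Y\operatorname{div}_\lambda\zeta+\big[\zeta\cdot\nabla_\lambda R^m+(\operatorname{cof}\nabla_\lambda\dot X)\nabla_\lambda\dot P\big],$$

$$R^c+\operatorname{div}_\lambda\zeta+\big[\operatorname{div}_\lambda(R^c\zeta)+\det\nabla_\lambda\dot X\big].$$

Suppose $\zeta,q,\nabla_\lambda q=\mathcal O(\Lambda^C\epsilon_i)$. Then the brackets are $\mathcal O(\Lambda^C\lambda\epsilon_i^2)$ by (13). Replacing $F^i$ by $\tilde F$ costs $\mathcal O(\Lambda^C\epsilon_i/\lambda)$. It therefore suffices to solve, up to errors of the latter size,

$$\mathcal L_{\tilde F}\zeta+(\operatorname{cof}\tilde F)\nabla_\lambda q=\mathsf f:=-R^m+YR^c,\qquad\operatorname{div}_\lambda\zeta=\mathsf h:=-R^c. \tag{15}$$

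Take

$$\zeta=\bar\zeta+(c_1-\alpha\,m\cdot\bar\zeta)\tau+\lambda^{-1}c_2m,\qquad q=\bar q+\lambda^{-1}q_1.$$

Here $\bar\zeta,\bar q$ are independent of $\theta$, and $c_1,c_2,q_1$ have zero mean in $\theta$. Up to terms carrying a factor $\lambda^{-1}$, the left sides of (15) are

$$\mathcal L_F\bar\zeta+(\operatorname{cof}F)\nabla\bar q+\mathcal L_F(c_1\tau)+\big\{\alpha(\partial_\tau\bar q)V^\perp-(m\cdot\bar\zeta)\mathcal L_F(\alpha\tau)\big\}-V^\perp\partial_\theta q_1,$$

$$\operatorname{div}\bar\zeta+\partial_\tau(c_1-\alpha\,m\cdot\bar\zeta)+|m|^2\partial_\theta c_2 .$$

The expression in braces has zero mean, and is orthogonal to $V$ by (12). The system is therefore triangular:

1. Obtain $(\bar\zeta,\bar q)$ from (9) with data $\langle\mathsf f\rangle,\langle\mathsf h\rangle$. We have $\int\langle\mathsf h\rangle=0$ because $R^c$ is a $\nabla_\lambda$-divergence. The difference between $\operatorname{cof}F$ and $F^{-T}$ carries a factor $\lambda^{-2}$.
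2. Solve $V\cdot\mathcal L_F(c_1\tau)=V\cdot(\mathsf f-\langle\mathsf f\rangle)$ with zero data at $t_-$, using Step 2.
3. The remaining momentum error is parallel to $V^\perp$ and has zero mean. Remove it with $q_1$, by integration in $\theta$.
4. Remove the remaining constraint error with $c_2$ in the same way.

All unknowns are $\mathcal O(\Lambda^C\epsilon_i)$, and their oscillating parts are supported in $\mathcal B$. The new residual is $\mathcal O(\Lambda^C\epsilon_i/\lambda)$, hence $\mathcal O(\epsilon_{i+1})$ if $Q_0$ is large.

**Step 6: truncation.** Stop at $i=2N$, evaluate the phase, and apply an even smooth Fourier cutoff at frequency $\lambda^2$. Each derivative of the evaluated increment costs $\lambda\Lambda\le\lambda^{3/2}$. So the truncation error is smaller than any prescribed power of $1/\lambda$. Only finitely many constants, depending on $N$, have been used, and $A_*(N)$ absorbs them. This gives (a).

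The mean of the total increment is $\mathcal O(\Lambda^C\lambda^{-2})$ and its oscillating part is $\mathcal O(\Lambda^C\lambda^{-1})$. This gives (c).

Finally, (14), (7) and Step 2 give (b) with $\varkappa=\chi f'(\lambda m\cdot(y-y^*))$. The errors are at most $A^C/\Lambda+\Lambda^C/\lambda\le1/A$. Every operation in the construction is continuous in $a$. ∎

## 4. Cusps reproduce

We first record a consequence of (5). Let $K\ge1$ and $t_+-t_0\le1/(5K)$. Suppose $H\le K$ on $[t_0,t_+]$ and

$$B(t_0)>0,\qquad|B'(t_0)|\le KB(t_0). \tag{16}$$

Then $(B'/B)'\ge-K-(B'/B)^2$. It follows that on $[t_0,t_+]$,

$$B>0,\qquad B'/B\ge-2K,\qquad B(s)\le2B(t)\quad(s\le t). \tag{17}$$

**Definition.** A frame $F$, a direction $\tau$ and a solution $a$ of (4) have a *cusp* at $t_c$ if

$$V_2(t_c)=0>V_2'(t_c),\qquad a(t_c)=1,\qquad a'(t_c)<0 .$$

The *scales* $L\ne0$ and $M,S>0$, and the *width* $d>0$, are defined by the following equations at $t_c$:

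$$L=V_1,\qquad M=-SV_2',\qquad gMS^2=L^2,\qquad Sa'=-d^2/2 .$$

Put $s=(t-t_c)/S$, $\phi=M/|L|$ and $\hat g=g/g(t_c)$. Write $V=(Lv_1,Mv_2)$ and $W=(w_1/M,w_2/L)$. Then (4) becomes

$$\big((v_1^2+\phi^2v_2^2)a_s\big)_s=-\hat gv_2a,\qquad v(0)=(1,0),\qquad\partial_sv_2(0)=-1. \tag{18}$$

The *core* is the time interval $|s|\le d$. The cusp is *$\Xi$-regular* if $S$, $\phi$ and the $C^2_s$ norms of $v,w,\hat g$ on the core are at most $\Xi$, and $|\det F-1|\le d$ there.

**Lemma 5.** There are absolute constants $0<\gamma_-<\gamma_+$ and $\Xi_*,c_*>0$ with the following property. Let $(F,\tau,a)$ have a $\Xi$-regular cusp of sufficiently small width $d\le d_0(\Xi,K)$. Let its core end at $t_+$, and let $t_0$ precede the core, with $t_+-t_0\le1/(5K)$. For $\gamma\in[\gamma_-,\gamma_+]$ set

$$\Delta=\gamma d^4LM,\qquad\tilde a=-\frac a{(1+d^3/3)\Delta},\qquad\tau^+=\tau+\Delta\tau_0. \tag{19}$$

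Suppose we are given the following, continuously in $\gamma$:

* a frame $F^+=F+\tilde aV\otimes m+E$, with $H^+\le K$ on $[t_0,t_+]$ and $\|E\|_{C^2}\le d^6\min(|L|,M,|L|^{-1},M^{-1})$;
* a solution $a^+$ of (4) for $(F^+,\tau^+)$ that satisfies (16).

Let $0<d_+\le d$, assume $|\det F^+-1|\le d_+$, and put $t^-=t_c+dS(2d^{1/4}-1)$.

Then for some $\gamma$, after multiplying $a^+$ by a positive constant, $(F^+,\tau^+,a^+)$ has a $\Xi_*$-regular cusp of width $d_+$ at a time $t_c^+$. Moreover:

(a) Its core lies in $(t^-,t_c)$. Its scales are comparable to $d^3L$, $d^4M$ and $dS$, with absolute positive constants.

(b) $B^+(t)\le\exp(-c_*d^{-1/4})\,B^+(t_c^+)$ for $t\in[t_0,t^-]$.

(c) $L^+h[a^+]\ge0$ on $[t^-,t_+]$.

(d) $W_1^+\le-c_*/(d^4M)$ on the old core.

*Proof.* **Rescaling.** Put $s=d(x-1)$ with $0\le x\le2$, and let

$$\ell(x)=\frac{x^2(3-x)}6,\qquad G=\ell\ell''=(1-x)\ell .$$

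Integrating (18) gives $a_s=(s^2-d^2)/2+O(d^3)$ and $a_{ss}=s+O(d^2)$ on the core. Hence, in $C^2_x$,

$$d^{-3}\Big(1-\frac a{1+d^3/3}\Big)=\ell+O(d),\qquad v_1=1+O(d),\qquad\frac{v_2}d=1-x+O(d).$$

Also $w_2=-1+O(d)$, because $\det(W,V)=1+O(d)$.

Write $V^+=(d^3Lv_1^+,\,d^4Mv_2^+)$ and $W^+=(w_1^+/(d^4M),\,w_2^+/(d^3L))$. By (6),

$$v^+=(\ell,\ G-\gamma)+O(d),\qquad w^+=\gamma^{-1}(-1,\ x-1)+O(d)\qquad\text{in }C^2_x. \tag{20}$$

This proves (d). With $r^2=(v_1^+)^2+d^2\phi^2(v_2^+)^2$, the new amplitude equation is $(r^2a^+_x)_x=-\hat gv_2^+a^+$.

Let $x_0=d^{1/4}$. For $x\ge x_0$ we have $r=\ell(1+O(\sqrt d))$ and

$$rr_{xx}=v_1^+v^+_{1,xx}+d^2\phi^2v_2^+v^+_{2,xx}+d^2\phi^2\frac{\det(v^+,v_x^+)^2}{r^2}=G+O(d).$$

By (17), $B^+>0$, and $Y:=B_x^+/B^+\ge-1$ for small $d$. By (5),

$$Y_x+Y^2=\frac\gamma{\ell^2}\big(1+O(\sqrt d)\big)\qquad(x_0\le x\le2). \tag{21}$$

**Amplification.** We compare with the equation $Y_x+Y^2=\kappa^2$. If the right side of (21) is at most $\kappa^2$ on an interval of length $l$, then at the right endpoint

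$$Y\le\kappa\coth\kappa l\le\kappa+1/l. \tag{22}$$

If it is at least $\kappa^2$, and both $\kappa$ and $\kappa l$ are large, then $Y\ge\kappa/2$ at that endpoint. Apply these comparisons on $[x/2,x]$. For a small fixed $x_1$ we obtain

$$0<Y\le C/x^2\ \text{ on }[2x_0,2],\qquad Y\ge c/x^2\ \text{ on }[2x_0,x_1]. \tag{23}$$

Positivity beyond $x_1$ follows from (21). The constants are uniform for $\gamma$ in compact subsets of $(0,\infty)$. Integrating (23) over $[2x_0,4x_0]$ and using (17) gives (b), for any new cusp located at $x\ge4x_0$.

**The sign of the Hessian.** We have

$$h[a^+]=g(t_c)\,d^3L\,a^+\Big[\hat gv_1^++2d^2\phi^2\frac{a_x^+}{a^+}\det(v^+,v_x^+)\Big].$$

For $x\ge2x_0$, the first term in brackets is at least $cx^2$. By (23), the second is $O(d^2/x^2)=O(dx^2)$. This proves (c).

**The new cusp.** On $[0,1]$, the function $G$ vanishes at both ends and has a single interior critical point, its maximum at $(3-\sqrt3)/2$. For $0<\gamma<\max G$, let $x_\gamma$ be the larger root of $G=\gamma$. By (20), $v_2^+$ has a simple zero $x_c=x_\gamma+O(d)$, with negative slope, that depends continuously on $\gamma$. We determine the sign of $a_x^+/a^+=Y-r_x/r$ at $x_c$.

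As $\gamma\to0$ we have $x_\gamma\to1$. Apply (22) on $[1/10,x_c]$ to get

$$Y(x_c)\le C\sqrt\gamma+(x_c-1/10)^{-1}.$$

This bound approaches $10/9$, whereas $\ell'(1)/\ell(1)=3/2$. So we can fix a small $\gamma_-$ for which $a_x^+/a^+\le-1/4$ at $x_c$, for all small $d$.

Next let $\gamma$ be near $\max G$. By (23), if $x_1$ is small enough, $Z=r^2a_x^+/a^+$ is bounded below at $x_1$ by a positive constant independent of such $\gamma$. On $[x_1,1]$,

$$Z_x=-\hat gv_2^+-Z^2/r^2\ge-(\max G-\gamma)-O(d)-CZ^2 .$$

So we can fix $\gamma_+<\max G$ for which $Z(x_c)>0$, for all small $d$.

For $\gamma\in[\gamma_-,\gamma_+]$, both $v_1^+(x_c)$ and $-v^+_{2,x}(x_c)$ are comparable to $1$. This gives the scales in (a). Together with (20), it gives an absolute regularity bound $\Xi_*$.

The quantity $S^+(a^+)'/a^+$ at $t_c^+$ is continuous in $\gamma$. It is at most $-c$ at $\gamma_-$ and positive at $\gamma_+$, so it takes the value $-d_+^2/2$. The new core has length $O(d_+)$ in the variable $x$, which completes (a). ∎

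## 5. The first cusp

In this section $g=1$, and $F^w$ denotes the central frame of the internal wave.

We use the following identity. If $a<1$ solves (4) for $V$, then

$$\frac a{1-a}\ \text{ solves (4) for }(1-a)V,\text{ with the same function }B. \tag{24}$$

Indeed, both solutions have the same flux $|V|^2a'$.

**Lemma 6.** Let $\frac43<q<2$. For $s_0\le0$ put $l=s^2-s_0^2-q$ and $r^2=1+l^2$. Let $\mathsf a$ be the solution of

$$(r^2\mathsf a')'=-2(l+q)\mathsf a \tag{25}$$

with $r\mathsf a\to1$ and $(r\mathsf a)'\to0$ at $-\infty$. There is a compact interval of negative parameters $s_0$ such that $\mathsf a>0$ on $(-\infty,s_0]$ for each of them, and $\mathsf a'(s_0)$ has opposite strict signs at the two endpoint parameters.

*Proof.* The function $\mathsf b=r\mathsf a$ solves $\mathsf b''=(l'^2/r^4-2q/r^2)\mathsf b$. This potential is $O(s^{-4})$. So $\mathsf a$ exists, depends continuously on $s_0$, and satisfies $\mathsf a'/\mathsf a=O(1/|s|)$ at $-\infty$.

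Call $s_0$ *good* if $\mathsf a>0$ on $(-\infty,s_0]$ and $\mathsf a'(s_0)\ge0$. In that case (25) shows that $\mathsf a$ is nondecreasing on $(-\infty,s_0]$. It follows that the good set is closed.

*The value $s_0=0$ is not good.* Suppose $\mathsf a>0$ on $(-\infty,0]$. For $\psi=\min(1,s^{-2})$, integrate the identity

$$r^2\psi'^2-2s^2\psi^2=r^2\mathsf a^2\big((\psi/\mathsf a)'\big)^2+(r^2\psi^2\mathsf a'/\mathsf a)' .$$

The boundary term at $-\infty$ vanishes. Therefore

$$r(0)^2\frac{\mathsf a'(0)}{\mathsf a(0)}\le\int_{-\infty}^0(r^2\psi'^2-2s^2\psi^2)\,ds=\frac4{15}(3q-4)(q-2)<0 .$$

*All very negative $s_0$ are good, with $\mathsf a'(s_0)>0$.* Let $\vartheta=\operatorname{arccot}l\in(0,\pi)$, so that $(r^2\vartheta')'=-2$. Then $\varphi=\mathsf a/\vartheta$ satisfies

$$(r^2\vartheta^2\varphi')'=2(\vartheta^{-1}-l-q)\,\vartheta^2\varphi,\qquad(\varphi,\varphi')\to(1,0)\text{ at }-\infty .$$

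For $s\le s_0$ we have $l\ge-q$. Hence $r\vartheta\asymp1$ and $\vartheta^{-1}-l$ is bounded there. By dominated convergence, $\int_{-\infty}^{s_0}(1+s_0-s)\vartheta^2\,ds\to0$ as $s_0\to-\infty$. The Volterra equation for $\varphi$ then gives $(\varphi,\varphi')\to(1,0)$ uniformly on $(-\infty,s_0]$. Since $\vartheta'(s_0)=2|s_0|/(1+q^2)$, the claim follows.

The unbounded component of the good set therefore ends at some $s^*<0$. Positivity of $\mathsf a$ persists for parameters near $s^*$, and some parameter just above $s^*$ has $\mathsf a'(s_0)<0$. Take that parameter as the right endpoint, and a very negative one as the left endpoint. ∎

**Lemma 7.** There exist a direction $\tau_1\in\mathcal C$, a growing Floquet solution $\tilde a_1$ for $(F^w,\tau_1)$, a compact interval $\mathcal J\subset\mathcal C$ and a continuous function $t_c$ on $\mathcal J$ with the following properties. Put $F^\sharp=F^w+\tilde a_1(F^w\tau_1)\otimes m_1$.

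(a) For $\tau\in\mathcal J$, the function $(F^\sharp\tau)_2$ has a zero with negative slope at $t_c(\tau)$. The incoming solution $a_\tau$ for $(F^\sharp,\tau)$ can be normalized by $a_\tau(t_c)=1$.

(b) The number $a_\tau'(t_c)$ has opposite strict signs at the endpoints of $\mathcal J$.

(c) If $a_\tau'(t_c)=0$, then $a_\tau(t)<1$ for all $t<t_c$.

*Proof.* Fix $\tau_1\in\mathcal C$, with vectors $V,W$ and growing Floquet solution $a$. This solution changes sign and tends to zero at $-\infty$. After normalization, there is therefore a time $t_p$ with $a(t_p)=1$, $a'(t_p)=0$, and $a<1$ before $t_p$. At $t_p$ put

$$R_0=|V|^2,\qquad k_0=-a''/2=V_2/(2R_0)>0,\qquad q=V_1/V_2\in(\tfrac43,2).$$

Write $W=\alpha V-V^\perp/|V|^2$. For a small $\kappa>0$, and $s_0$ in the interval of Lemma 6, take

$$\tilde a_1=a/\kappa,\qquad\tau=\tau_1+\Delta\tau_0,\qquad\Delta=-\kappa-\kappa^2\Big(\frac{s_0^2+q}{R_0}-\alpha(t_p)\Big).$$

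These directions form $\mathcal J$. By (6),

$$V^+:=F^\sharp\tau=\big(1+\Delta(\tilde a_1+\alpha)\big)V-\Delta V^\perp/|V|^2. \tag{26}$$

Let $a^+$ be the incoming solution for $V^+$, and let $B^+=|V^+|a^+$. We let $\kappa\to0$. All limits below are uniform in $s_0$.

*Outer region.* Fix a small $\eta>0$. On $(-\infty,t_p-\eta]$ we have $V^+\to(1-a)V$, and $V^+-F^w\tau=O(|a|)$. By (24) and the continuity of incoming solutions, a suitable normalization gives $a^+\to a/(1-a)$ uniformly there. Also $B^+\to|V|a$ in $C^1$ near $t_p-\eta$.

*Inner region.* Put $t=t_p+s\sqrt{\kappa/(k_0R_0)}$. Taylor expansion of (26) gives

$$\frac{R_0}\kappa V^+\to l(s)V(t_p)+V(t_p)^\perp\qquad\text{in }C^2_{\rm loc}. \tag{27}$$

So (4) converges to (25). The second component of the limit in (27) is $V_2(t_p)(s^2-s_0^2)$. Hence $V_2^+$ has a simple zero $t_c$ near $s=s_0$, with negative slope. By (26) and (27), $V_2^+>0$ on $[t_p-\eta,t_c)$.

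*Matching.* For $|t-t_p|\le\eta$ put $e=\kappa+(t-t_p)^2$. From (26),

$$|V^+|\asymp e,\qquad\det(V^+,V^{+\prime})=O(e^2+\kappa\sqrt e),\qquad V^+\cdot V^\perp=O(\kappa).$$

Since $h[\tilde a_1]=O(1/\kappa)$, formulas (5) and (7) give $U^+=O(1+\kappa/e^2)$. Thus $Y=B_s^+/B^+$ satisfies

$$|Y_s+Y^2|\le C(\kappa+s^{-4}).$$

At $t_p-\eta$ we have $|Y|\le C\sqrt\kappa$. Both constants are independent of $\eta$ once $\kappa$ is small, and the $s$-interval has length $O(\eta/\sqrt\kappa)$. For $\eta$ small and $s_1$ large, integration and a continuity argument give

$$|Y|\le C'(\sqrt\kappa+|s|^{-3})\qquad\text{for }s\le-s_1 .$$

Consequently $B^+\asymp1$ up to $s=-s_1$. Every subsequential limit of $B^+$ solves the equation for $\mathsf b$ and has logarithmic derivative $O(|s|^{-3})$ at $-\infty$. It is therefore a positive multiple of $\mathsf b$, because every independent solution grows linearly.

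Lemma 6 now gives (a) and (b). It also shows that $a^+>0$ on $[t_p-\eta,t_c]$ and that $a^+(t_c)\asymp1/\kappa$.

Suppose $(a^+)'(t_c)=0$. The flux $|V^+|^2(a^+)'$ strictly decreases on $[t_p-\eta,t_c]$, so $a^+$ strictly increases there. Before $t_p-\eta$ it is bounded independently of $\kappa$. This proves (c) for a fixed small $\kappa$. ∎

## 6. Proof of Theorem 2

### 6.1. Parameters

Fix $k,\varepsilon$ and the objects of Lemma 7. Fix also $t^\sharp>1+\max_{\mathcal J}t_c$.

We choose, in this order, a large $D\ge100$, a large $Q\ge\max(D,(k+1)Q_0)$, a small $d>0$, and finally $\nu_0$. Constants $C,C_1,C_2,C_3$ below are independent of $j$, $D$ and $Q$, once $d$ is small enough. Set

$$d_j=d^{D^{j-2}}\ (j\ge2),\qquad A_1=e^{d^{-9}},\qquad\lambda_j=A_j^{Q_j},\qquad A_{j+1}=\lambda_j^{Q_j},\qquad N_j=Q_j^6 .$$

Here $Q_1=\dots=Q_4=Q$. For $j\ge4$, let $Q_{j+1}=Q_j+1$ if $A_{j+1}\ge A_*((Q_j+1)^6)$, and let $Q_{j+1}=Q_j$ otherwise. Then $Q_j\to\infty$, and $A_j\ge A_*(N_j)$ for all $j$ if $d$ is small. The starting time is $-T$, where

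$$T=\frac2\mu(2k+3)\log\lambda_3 .$$

We have $\log A_j\ge Q^{2j-2}d^{-9}$ and $\log\lambda_j\le(Q+j)^{2j}d^{-9}$. Hence, for small $d$,

$$A_j\ge d_j^{-100}\quad(j\ge2),\qquad c_*d_{j-1}^{-1/4}\ge(N_j+2)\log\lambda_j\quad(j\ge4). \tag{28}$$

Choose $\nu_0$ so that, for $\nu\le\nu_0$, the function (3) is defined on $I_1=[-T,t^\sharp]$ and satisfies $\|g-1\|_{C^2(I_1)}\le\lambda_1^{-N_1-1}$.

We construct $A_{j+1}$-states $\mathcal U_j$ on decreasing intervals $I_j$ that start at $-T$. For $j\ge1$ their residuals are at most $\lambda_j^{-N_j}$. They will also satisfy, at every $y$,

$$|F_j-F^w|+|\partial_t(F_j-F^w)|\le Cd^{-4}e^{\mu t/2}+C/A_1. \tag{29}$$

For $j\le2$, this holds on the whole interval. For $j\ge3$, it holds up to a time $t_0$ fixed below.

By Lemma 3, (29) implies, on the same time range and for every direction,

$$\int(\Gamma_j-\mu)_+\le Cd^{-8}\le\log A_1,\qquad\int(\Gamma_j+|\mathsf M|)\le C_1T. \tag{30}$$

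Here $\mathsf M$ is the central coefficient matrix. We used $F^{-1}=(\operatorname{cof}F)^T/\det F$, the bound $|\mathsf M|\le C(1+|F(t,y^*)|^2)$, and $T\ge d^{-9}$.

We take $C_1\ge\mu$ and fix $Q$ so large that

$$e^{4C_1T}\le A_4=\lambda_3^Q. \tag{31}$$

The weight in case (F) is then at least $1/A_4=\lambda_1^{-Q^5}$. The choice $N_j=Q_j^6$ therefore ensures that each state meets the residual hypothesis of the next application of Proposition 4. Stage $j$ applies that proposition with parameters $(A_j,\lambda_j,N_j)$.

### 6.2. The first two stages

Let $\mathcal U_0$ be a smooth Fourier truncation of $(X^w,P^w)$ at frequency $A_1$. Since $T$ is a fixed multiple of $\log A_1$, Lemma 3(a) makes the truncation error smaller than any fixed power of $1/A_1$. So $\mathcal U_0$ is an $A_1$-state on $I_1$, with residual at most $\lambda_1^{-N_1}$.

**Stage 1.** Apply Proposition 4 in case (F), with direction $\tau_1$ and the incoming solution asymptotic to $\tilde a_1$. Condition (8) holds because $|z|\asymp e^{\sigma t}$ and $2\sigma>\mu$. This gives $\mathcal U_1$ and (29).

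As $d\to0$, the central frame of $\mathcal U_1$ converges to $F^\sharp$ in $C^2_{\rm loc}$. The difference of the coefficient matrices tends to zero in $L^1(-\infty,t^\sharp)$, because $T/A_1\to0$.

By Lemma 7(a),(b) and the intermediate value theorem, there is $\tau_2\in\mathcal J$ whose incoming solution $a_2$ has a cusp of width exactly $d=d_2$, at a time $t_2$. This cusp is $\Xi$-regular for a fixed $\Xi$, and its scales are comparable to $1$ in size.

As $d\to0$, the direction $\tau_2$ approaches the compact set of directions covered by Lemma 7(c). We can therefore fix $K\ge2$ and then $0<\eta\le1/(10K)$, both independent of $d$, so that the following hold with $t_0=t_2-\eta$:

* $H_1\le K-1$ everywhere.
* On $[t_0,t_2+\eta]$ we have $B_2>0$, $|B_2'|\le KB_2/2$ and $L_2h[a_2]>0$.
* $\sup_{t\le t_0}a_2\le1-c$ for a fixed $c>0$.

For the sign of $h$, note that $h[a_2](t_2)=g(t_2)L_2+O(d^2)$.

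From now on, $I_j$ ends at the right end of the core of the $j$-th cusp. We call $I_j\cap[t_0,\infty)$ the *window*. Its length is at most $1/(5K)$.

**Stage 2.** For each $\gamma\in[\gamma_-,\gamma_+]$, define $\tilde a_2$ and $\tau_3$ by (19). Insert $\tilde a_2$ into $\mathcal U_1$ in case (F). Its vector $z$ has size comparable to $d^{-4}e^{\sigma t}$, so (8) and (29) hold.

In the window, $h[\tilde a_2]\le0$ and $\varkappa\ge-1/A_2$. Hence $H_2\le K-1+d$ there.

Let $a_3$ be the incoming solution for the new central frame and $\tau_3$. We claim that, with the appropriate sign, it satisfies (16) for small $d$, uniformly in $\gamma$.

Take any sequence $d\to0$, and pass to a subsequence along which $\tau_2\to\tau$. By (6), for $t\le t_0$,

$$F_2\tau_3\to(1-a_\tau)F^\sharp\tau\ \text{ in }C^1_{\rm loc},\qquad|(F_2-F^w)\tau_3|\le Ce^{\mu t/2}+C/A_1 .$$

The limit is bounded away from zero. Continuity of incoming solutions and (24) show that, after normalization, $B_3-B_2$ and its derivative tend to zero at $t_0$. This proves the claim.

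Lemma 5 now selects $\gamma$, and hence $\mathcal U_2$, so that $a_3$ has a cusp of width $d_3$.

### 6.3. All later stages

Let $j\ge3$. Assume that $\mathcal U_{j-1}$ has been constructed, satisfies (29), and has the following properties.

(i) Its central frame has $C^2$ norm at most $d_{j-1}^{-5}$.

(ii) $H_{j-1}\le K-1+\sum_{i=2}^{j-1}d_i$ in the window.

(iii) The triple $(F_{j-1},\tau_j,a_j)$ satisfies (16) and has a cusp of width $d_j$ supplied by Lemma 5. Its scales satisfy $d_{j-1}^5\le|L_j|,M_j\le1$.

These hold for $j=3$. Write $t_j^-$ for the time $t^-$ in that application of Lemma 5. For each $\gamma$, define $\tilde a_j$ and $\tau_{j+1}$ by (19), and let $\tilde z_j$ be the vector $z$ of $\tilde a_j$. The changes of direction have a small sum, so $|\tau_{j+1}|\le3$.

**Bounds in the window.** By (i), the quantities $|V|,|V'|,|V''|,|V|^{-1},|U|$ are at most $d_{j-1}^{-C}$. The Riccati equation and (17) give $-2K\le B_j'/B_j\le d_{j-1}^{-C}$. So $|z_j|$ and $B_j$ are comparable up to a factor $d_{j-1}^{-C}$. Also $a_j\asymp1$ on the core.

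By (17) and Lemma 5(b), for $s\le t$ in the window,

$$|\tilde z_j(t)|\le d_j^{-4}d_{j-1}^{-C_2},\qquad|\tilde z_j(s)|\le d_{j-1}^{-C_2}|\tilde z_j(t)|, \tag{32}$$

and

$$|\tilde z_j|\le d_j^{-4}d_{j-1}^{-C_2}\exp(-c_*d_{j-1}^{-1/4})\qquad\text{on }[t_0,t_j^-]. \tag{33}$$

By (4), the quantity $h[\tilde a_j]$, the matrix $\tilde a_jV\otimes m$ and its first two time derivatives are at most $d_{j-1}^{-C_3}|\tilde z_j|$. We fix $D\ge2(C_2+C_3)$. Then these quantities, and $|\tilde z_j|$, are at most $d_j^{-9/2}$ in the window.

**Bounds before the window.** For $j=3$ the solution is incoming. So $|\tilde z_3(t)|\asymp e^{\sigma t}|\tilde z_3(t_0)|$ for $t\le t_0$. Together with (32), this gives (8) in case (F). Hypothesis (F) itself follows from (30) for $\mathcal U_2$.

For $j\ge4$, (30) shows that $|\tilde z_j|$ varies by at most a factor $e^{C_1T}$ on $[-T,t_0]$. Then (28) and (31)–(33) give (8) with $\bar\rho=1$. They also give

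$$|\tilde z_j|\le\lambda_j^{-N_j}\qquad\text{on }[-T,t_j^-]. \tag{34}$$

Hypothesis (B) follows from (ii), (30) and (31).

**Insertion.** Apply Proposition 4, in case (F) for $j=3$ and in case (B) for $j\ge4$. The bounds above give (i) for the new state.

For $t\le t_0$, the addition to the left side of (29) is at most $e^{\mu t/2}+C/A_3$ if $j=3$, and at most $C/A_j$ if $j\ge4$. These additions are summable, so (29) holds with a uniform constant.

On $[t_0,t_j^-]$, (33) gives $|h[\tilde a_j]|\le d_j/2$. After $t_j^-$, Lemma 5(c) and (19) give $h[\tilde a_j]\le0$. There $\varkappa h[\tilde a_j]\le d_j^{-5}/A_j\le d_j/2$. This proves (ii) for the new state, for every $\gamma$.

Finally, let $a_{j+1}$ solve (4) for the new central frame and $\tau_{j+1}$, with $B(t_0)=1$ and $B'(t_0)=0$. The frame error is at most $1/A_j\le d_j^{100}$. The determinant error is at most $\lambda_j^{-N_j}\le d_{j+1}$. So Lemma 5 applies. It selects $\gamma$ and gives (iii). This completes the induction.

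### 6.4. The limit

The cores are nested and shrink to a single time $t_*<t^\sharp$. The times $t_j^-$ increase strictly to $t_*$.

**Convergence.** Fix $l$ and $t<t_*$. For large $j$ we have $t<t_j^-$ and $l\le Q_j/Q_0$. By Proposition 4(c) and (34), the $j$-th increment is then at most $2/\lambda_j$ in $C^l$ on $[-T,t]$. So $X_j$ converges in $C_t^2C_y^\infty$, and $P_j$ converges in $C_tC_y^\infty$, locally on $[-T,t_*)$. The residuals tend to zero, so the limit $(X,P)$ is an exact solution.

**Initial data.** For $j\le3$, the weight $\rho_j=|\tilde z_j|/A_j$ satisfies

$$\rho_j(-T)\le e^{-\mu T/2}=\lambda_3^{-2k-3}.$$

For $j\ge4$ we have (34). By Proposition 4(c), every increment at time $-T$ is at most $2/\lambda_j$ in $C^{k+1}$. Hence $X-X^w$ and $X_t-X^w_t$ are $O(1/A_1)$ in $C^{k+1}$ at that time.

The derivatives of $X^w(-T)$ and of its inverse grow at most polynomially in $T$, which is a fixed multiple of $\log A_1$. So the Eulerian data are within $\varepsilon$ of $(u^w,b^w)(-T)$ in $C^k$ when $d$ is small. A horizontal translation replaces this by $(u^w,b^w)(0)$.

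**Blowup.** The time $t_{j+1}^-$ lies in the $j$-th core. For $j\ge3$, Lemma 5(d) gives $(F_j\tau_0)_1\le-c_*d_j^{-4}$ at $(t_{j+1}^-,y^*)$. By (34) and Proposition 4(c), all later stages change this value by at most $\sum_{i>j}C/\lambda_i\le1$. Therefore

$$\partial_2b\big(t_{j+1}^-,X(t_{j+1}^-,y^*)\big)\le-c_*d_j^{-4}+1\longrightarrow-\infty .$$

Also $\rho_j\le A_j^{-1/2}$ at all times. So Proposition 4(c) with $l=0$ shows that $X-X^w$ is uniformly small. The path $X(t,y^*)$ therefore stays near the middle of the channel.

The change of time in Section 2.1 maps $[-T,t_*)$ to a finite interval $[0,T_*)$. It preserves the initial data and the buoyancy. This proves (2), and with it Theorems 2 and 1. ∎

## References

1. Á. Castro, D. Córdoba, D. Lear, *On the asymptotic stability of stratified solutions for the 2D Boussinesq equations with a velocity damping term*, Math. Models Methods Appl. Sci. 29 (2019).
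2. R. Bianchini, V. Conti, *Sharp asymptotic stability of the 2D Boussinesq equations with damped velocity and relaxation towards IPM*, arXiv:2612.07678.
3. C. Jurja, K. Widmayer, *Long-time stability of a stably stratified rest state in the inviscid 2D Boussinesq equation*, Arch. Ration. Mech. Anal.
4. R. Bianchini, L. Martínez-Zoroa, *Non existence of the stable 2D Boussinesq equations in $H^2$ via density-vorticity feedback*, arXiv:2609.38584.
5. R. Bianchini, A. Maspero, S. Pasquali, *Instabilities of internal gravity waves in the two-dimensional Boussinesq system*, arXiv:2507.10390.
6. R. Bianchini, L. Franzoi, A. Maspero, *Nonlinear instability of internal waves in the two-dimensional Boussinesq equations*, arXiv:2612.05988.
7. J. Chen, T. Y. Hou, *Stable nearly self-similar blowup of the 2D Boussinesq and 3D Euler equations with smooth data I, II*, arXiv:2210.07191, arXiv:2305.05660.
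8. D. Córdoba, A. Laín-Sanclemente, L. Martínez-Zoroa, *Finite-time singularity via multi-layer degenerate pendula for the 2D Boussinesq equation with uniform $C^{1,\sqrt{4/3}-1-\varepsilon}\cap L^2$ force*, arXiv:2505.20988.
9. L. Alpöge, T. Buckmaster, *Blowup for the Boussinesq equations with smooth forcing*, manuscript, 2026.
10. OpenAI, *Finite time blowup for the Euler equation*, manuscript, 2026.
11. L. Alpöge, T. Buckmaster, M. P. Coiculescu, *Finite-time singularity formation for the three-dimensional Euler equations*, arXiv:2611.26772.
12. Chen, Hou, Xiang, *On finite-time blow-up of the 2D inviscid Boussinesq equations*, preprint, 2026 (cited as described in [13]).
13. F. Shao, D. Wei, Z. Zhang, *Finite-time blow-up for axisymmetric Euler equations with swirl*, arXiv:2612.10322.
14. D. Córdoba, L. Martínez-Zoroa, *Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source*, arXiv:2410.22920.
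15. A. Lifschitz, E. Hameiri, *Local stability conditions in fluid dynamics*, Phys. Fluids A 3 (1991).
16. E. Grenier, *On the nonlinear instability of Euler and Prandtl equations*, Comm. Pure Appl. Math. 53 (2000).
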